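\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Prob}{\mathbf P}
\newcommand{\Ex}{\mathbf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Lifshitz tails to all orders]{A proof of the Luck--Nieuwenhuizen expansion for Lifshitz tails}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N(E)$ be the integrated density of states of the Anderson model on $\Z^d$, $d\ge2$, with an i.i.d.\ potential whose essential infimum is $0$. We show that, for every non-degenerate single-site law, $-\log N(E)$ equals the cost of Lifshitz's optimal fluctuation at an energy $E+O(E^{3/2}\log(1/E))$. For laws that begin with a power, such as the uniform law, we deduce a complete asymptotic expansion of $\log N(E)$ with universal coefficients, of which only the first term was known rigorously. Such an expansion was predicted by Luck and Nieuwenhuizen.
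\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

The Anderson model is the random operator $H=-\Delta+V$ on $\ell^2(\Z^d)$, where $\Delta\phi(x)=\sum_{y\sim x}(\phi(y)-\phi(x))$ and the $V(x)$ are independent real random variables with a common law $\mu$. Throughout we assume that
\[
d\ge2,\qquad \inf\operatorname{supp}\mu=0,\qquad \mu(\{0\})<1 .
\]
For a finite set $B$, let $H_B$ be the compression of $H$ to functions vanishing outside $B$, and let $\lambda(B)$ be its smallest eigenvalue. With $B_n=\{1,\dots,n\}^d$, the integrated density of states is
\[
N(E):=\lim_{n\to\infty}n^{-d}\,\Ex\,\#\{\text{eigenvalues of $H_{B_n}$ that are at most }E\}.
\]
Let $b(r)$ be the radial solution of $\Delta b+b=0$ in $\R^d$ with $b(0)=1$. Let $j$ be its first zero and $\omega$ the volume of the unit ball.

Lifshitz \cite{Li1} argued that a small eigenvalue $E$ requires a ball of radius about $jE^{-1/2}$ on which $V$ is atypically small. When $\mu$ has an atom at $0$ this gives $\log N(E)\sim\omega j^dE^{-d/2}\log\mu(\{0\})$. Rigorous results of this kind go back to Donsker and Varadhan \cite{DV}; see also \cite{An,Si,Sz}. The uniform law has no atom. It belongs to the class
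\begin{equation}\label{eq:power}
\mu([0,v])=Av^\beta\left(1+O(v^\kappa)\right)\quad\text{as }v\downarrow0,\qquad A,\beta,\kappa>0,
\end{equation}
for which the depth and profile of the well must be optimized along with its size.

Politi and Schneider \cite{PS} found a logarithmic correction for continuous laws in one dimension. Luck and Nieuwenhuizen \cite{LN} derived a universal expansion to all orders in a logarithmic variable, and went on to treat arbitrary dimension in \cite{NL}. These derivations are not rigorous. In our notation, and leaving aside the values of the coefficients, the prediction is the following.

\begin{conjecture}\label{conj}
If $\mu$ satisfies \eqref{eq:power}, then for a suitable constant $v_0=v_0(A,\beta)$ the quantity $\beta^{-1}E^{d/2}\log N(E)$ has a complete asymptotic expansion in terms of $\log(v_0/E)$, and this expansion depends only on $d$.
\end{conjecture}

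Biskup and K\"onig \cite[Theorem 1.3]{BK} found the leading term of $\log N(E)$ under a scaling assumption on $\mu$. In the case \eqref{eq:power}, which is worked out in \cite{SM}, their theorem reads
\[
-\log N(E)\sim\beta\omega j^dE^{-d/2}\log(1/E).
\]
To our knowledge no further term has been proved for $d\ge2$. We obtain all of them. Set
\begin{equation}\label{eq:v0}
v_0:=\frac\beta e\left(A\,\Gamma(\beta+1)\right)^{-1/\beta},\qquad L:=\log\frac{v_0}E,
\end{equation}
and let $X>1$ solve $X-\log X=L$.

\begin{theorem}\label{thm:expansion}
Conjecture \ref{conj} holds. There are constants $a_0,a_1,\dots$, depending only on $d$, such that for every $\mu$ satisfying \eqref{eq:power} and every $n\ge1$,
\[
-\log N(E)=\beta\omega j^dE^{-d/2}\left(X+\sum_{k=0}^{n-1}\frac{a_k}{X^k}+O_n\left(X^{-n}\right)\right)
\]
as $E\downarrow0$. The first of them is
\begin{equation}\label{eq:a0}
a_0=1+\frac{2d}{j^d}\int_0^j\log\left(\frac{b(r)}{|b'(j)|}\right)r^{d-1}\,dr .
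\end{equation}
\end{theorem}

For example, in dimension three $b(r)=\sin r/r$, and the Fourier series of $\log\sin r$ gives $a_0=\frac53-\log4-3\zeta(3)/\pi^2$. So for the uniform law on $[0,1]$,
\[
-\log N(E)=\frac{4\pi^4}{3E^{3/2}}\left(\log\frac1{4E}+\log\log\frac1E+\frac23-\frac{3\zeta(3)}{\pi^2}+o(1)\right).
\]

Theorem \ref{thm:expansion} comes from a result that holds for every $\mu$. Define
\[
\Lambda(u):=-\log\Ex\,e^{-uV(0)},\qquad J(v):=\sup_{u\ge0}\left(\Lambda(u)-uv\right),
\]
with $J(\infty)=0$ and $0\cdot\infty=0$. Thus $J$ is the Cram\'er rate function for lower deviations. The optimal fluctuation method of Halperin and Lax \cite{HL}, Zittartz and Langer \cite{ZL}, and Lifshitz \cite{Li2} approximates $-\log N(E)$ by the cost of the cheapest well that holds a state of energy $E$. Here that cost is
\begin{equation}\label{eq:S}
S(E):=\inf\left\{\int_{\R^d}J(v)\ :\ \int_{\R^d}\left(|\nabla f|^2+vf^2\right)\le E\int_{\R^d}f^2\right\},
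\end{equation}
the infimum being over measurable $v:\R^d\to[0,\infty]$ and nonzero $f\in H^1(\R^d)$. Put
\[
\delta=\delta(E):=\sqrt E\,\log(1/E).
\]

\begin{theorem}\label{thm:general}
For every $\mu$ there is a constant $C=C(d,\mu)$ such that, for all small $E$,
\[
S\left((1+C\delta)E\right)\le-\log N(E)\le S\left((1-C\delta)E\right).
\]
\end{theorem}

No regularity or moment assumption is made. Limiting forms of \eqref{eq:S} appear in \cite{BK,HKM}, where they give leading asymptotics under regular variation hypotheses. Without such hypotheses, the landscape law \cite{AFMWZ} gives two-sided bounds in which the energy is changed by a constant factor.

\begin{remark}
Moving the wall of a well of radius $E^{-1/2}$ by one lattice spacing changes its energy by about $E^{3/2}$. Corrections of this surface order were predicted for traps by Lubensky \cite{Lu}. We therefore do not expect that the power of $E$ in $\delta$ can be improved. We do not determine the surface term, and we do not claim that the logarithm in $\delta$ is needed.
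\end{remark}

Theorem \ref{thm:general} also locates the ground state energy of a large box. S\'anchez-Mendoza \cite{SM} found its leading term for laws with an atom or a power at $0$. Let $E_n:=\inf\{E:S(E)\le d\log n\}$.

\begin{theorem}\label{thm:box}
For every $\mu$, almost surely,
\[
\lambda(B_n)=E_n+O\left(E_n^{3/2}\log(1/E_n)\right)\quad\text{as }n\to\infty .
\]
\end{theorem}

\section{The Approach}\label{sec:approach}

In this section we fix notation, reduce to a finite box, and outline the argument.

\subsection{Setup}
The constants $c,C$, and those implied by $O$ and $\ll$, depend only on $d$ and $\mu$, and on the order of an expansion where there is one. The energy $E$ is small unless we say otherwise. We write $f\wedge a=\min(f,a)$ and $f_+=\max(f,0)$.

A \emph{test function} is a nonzero, nonnegative function that either lies in $H^1(\R^d)$ or is finitely supported on $\Z^d$. We use the same notation in both cases. On the lattice, integrals are sums and $\|\nabla f\|^2$ is the sum of $(f(x)-f(y))^2$ over all edges. Unmarked norms are $L^2$ norms. Define
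\begin{gather*}
K_f(t):=\int\Lambda(tf^2),\qquad m_E(f):=E\|f\|^2-\|\nabla f\|^2,\\
I_E(f):=\sup_{t\ge0}\left(K_f(t)-t\,m_E(f)\right).
\end{gather*}
Multiplying $f$ by a positive constant does not change $I_E(f)$. If $I_E(f)<\infty$, then $m_E(f)\ge0$. For a lattice test function $\phi$ we have $\Ex\exp(-t\sum V\phi^2)=e^{-K_\phi(t)}$, so Markov's inequality gives
\begin{equation}\label{eq:chernoff}
\Prob\left(\ip\phi{H\phi}\le E\|\phi\|^2\right)\le e^{-I_E(\phi)} .
\end{equation}

The following bracketing is standard.

\begin{lemma}\label{lem:bracket}
For all $n\ge1$,
\[
(n+1)^{-d}\,\Prob(\lambda(B_n)\le E)\le N(E)\le2^d\,\Prob\left(\lambda(B_{2n})\le E+Cn^{-2}\right).
\]
\end{lemma}

\begin{proof}
The translates of $B_n$ by $(n+1)\Z^d$ are pairwise non-adjacent, so the first inequality follows from the min-max principle.

For $k\in\Z^d$ let $\chi_k(x)=\prod_i\cos(\pi(x_i-nk_i)/2n)$ if $\|x-nk\|_\infty<n$, and let $\chi_k(x)=0$ otherwise. Then $\sum_k\chi_k^2=1$, and $\sum_k(\chi_k(x)-\chi_k(y))^2\ll n^{-2}$ for $x\sim y$. Expanding the squares gives
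\[
\sum_k\ip{\chi_k\phi}{H\chi_k\phi}\le\ip\phi{H\phi}+Cn^{-2}\|\phi\|^2 .
\]
Call the support of $\chi_k$ low if its smallest eigenvalue is at most $E+Cn^{-2}$. A nonzero $\phi$ vanishing on all low supports has $\ip\phi{H\phi}>E\|\phi\|^2$. So the number of eigenvalues up to $E$ in a box is at most the number of its sites that lie in a low support. Each site lies in at most $2^d$ supports, and each support lies in a translate of $B_{2n}$.
\end{proof}

\subsection{Method of Proof}
Inequality \eqref{eq:chernoff} would give the upper bound on $N(E)$ if the ground state were not random. We show that it can be replaced by one of a small number of deterministic functions. Write $\rho=E^{-1/2}$, and consider a ground state $\psi$ of height $\rho$ on a region of volume $\rho^d$. Whatever the potential, $-\Delta\psi\le E\psi$. Since $\Delta\psi$ sums to zero, its $\ell^1$ norm is then $O(\rho^{d-1})$. A function with this property is determined, up to a bounded error, by its values at about $\rho^{d-1}$ well-chosen sites. The union bound therefore costs only a surface term, up to logarithms.

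Reducing a nonlinear event to a net of linear ones is familiar from nonlinear large deviations \cite{CD,CoD}. The sites are chosen by the orthogonal greedy algorithm, and we use the analysis of DeVore and Temlyakov \cite{DT}.

For a power law, the optimal $f$ in \eqref{eq:S} is governed, after scaling, by the equation $\Delta f+f=\eps/f$, with $\eps$ of order $1/L$. The perturbation is singular at the edge of the well. When $f$ is taken as the independent variable, however, it enters only through the slowly varying quantity $\eps\log f$. We expand down to a very small height, and cross the remaining layer with an energy identity.

Section \ref{sec:var} collects properties of $S$, and Section \ref{sec:lattice} compares lattice and continuum test functions. Sections \ref{sec:upper} and \ref{sec:lower} bound the probability of a small eigenvalue from above and below. Section \ref{sec:well} solves the variational problem for a power law. The theorems are deduced in Sections \ref{sec:proofs} and \ref{sec:box}.

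\section{Calculations on the Variational Problem}\label{sec:var}

In this section $\Lambda$ may be any continuous, concave, nondecreasing function on $[0,\infty)$ that is $C^1$ on $(0,\infty)$ and satisfies $\Lambda(0)=0<\Lambda(1)$ and $\Lambda(u)=o(u)$ as $u\to\infty$. The quantities $J$, $S$ and $I_E$ are defined from $\Lambda$ as before. The function attached to $\mu$ qualifies, because $\Lambda(u)\le uv-\log\mu([0,v])$ for every $v>0$. We will often use
\begin{equation}\label{eq:concave}
\Lambda(uy)\ge\Lambda(u)\,(y\wedge1).
\end{equation}

\begin{lemma}\label{lem:dual}
Let $E<\Lambda(1)$ and let $f$ be a test function. Then
\[
I_E(f)=\inf\left\{\int J(v):\int vf^2\le m_E(f)\right\}.
\]
If $I_E(f)<\infty$, the infimum is attained by a potential that is finite where $f>0$. If also $m_E(f)>0$, this potential equals $\Lambda'(tf^2)$ there, for some $t>0$. In particular, $S(E)$ is the infimum of $I_E$ over continuum test functions.
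\end{lemma}

\begin{proof}
Integrating $\Lambda(tf^2)\le tvf^2+J(v)$ shows that $I_E(f)$ is at most the infimum. Suppose that $I_E(f)<\infty$, and put $v=\infty$ where $f=0$. If $m_E(f)=0$, put $v=0$ elsewhere. Then $\int J(v)=I_E(f)$ by monotone convergence.

Now let $m_E(f)>0$. By dominated convergence $K_f(t)=o(t)$ as $t\to\infty$. By \eqref{eq:concave}, $\liminf_{t\to0}K_f(t)/t\ge\Lambda(1)\|f\|^2>m_E(f)$. So the supremum defining $I_E(f)$ is attained at some $t>0$. Since $u\Lambda'(u)\le\Lambda(u)$ we may differentiate under the integral, and $v=\Lambda'(tf^2)$ satisfies $\int vf^2=m_E(f)$. Finally $J(v)=\Lambda(tf^2)-tvf^2$, which integrates to $I_E(f)$.
\end{proof}

\begin{lemma}\label{lem:trunc}
Suppose $I_E(f)<\infty$ and $(2E/\Lambda(1))^{1/2}\le\eta<1$. Choose $a>0$ with $\|f\wedge a\|=\eta\|f\|$. Then $\|(f-a)_+\|\ge(1-\eta)\|f\|$ and
\[
|\{f>a\}|\le a^{-2}\|f\wedge a\|^2\le2I_E(f)/\Lambda(1).
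\]
\end{lemma}

\begin{proof}
Only the last inequality needs proof. Taking $t=a^{-2}$ and using \eqref{eq:concave}, we get
\[
a^2I_E(f)\ge\Lambda(1)\|f\wedge a\|^2-E\|f\|^2\ge\tfrac12\Lambda(1)\|f\wedge a\|^2.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:scale}
For small $E$ we have $E^{-d/2}\ll S(E)<\infty$. For $\theta\ge1$,
\begin{equation}\label{eq:scale}
S(\theta E)\le\theta^{-d/2}S(E)\le\theta^{-1}S(E).
\end{equation}
\end{lemma}

\begin{proof}
A smooth compactly supported $f$ with $m_E(f)>0$ has $I_E(f)<\infty$. For the lower bound, apply Lemma \ref{lem:trunc} with $\eta=1/2$. The function $(f-a)_+$ has Rayleigh quotient at most $4E$, so $|\{f>a\}|\gg E^{-d/2}$ by the Faber--Krahn inequality. For \eqref{eq:scale}, replace $f(x)$ and $v(x)$ in \eqref{eq:S} by $f(\sqrt\theta x)$ and $v(\sqrt\theta x)$.
\end{proof}

By \eqref{eq:scale}, a factor $1+O(\eta)$ in front of $S$ can be absorbed by a factor $1+O(\eta)$ in its argument. In the next lemma the two functions need not live on the same space.

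\begin{lemma}\label{lem:compare}
Let $\eta\le1/2$ and $E'=(1+10\eta)E$. Suppose that $I_E(f)<\infty$, $\|\nabla g\|\le\|\nabla f\|$ and $\|g\|\ge(1-\eta)\|f\|$. Then
\[
m_{E'}(g)\ge(1+\eta)m_E(f)\ge0 .
\]
If moreover $K_g\le(1+\eta)K_f$, then $I_{E'}(g)\le(1+\eta)I_E(f)$.
\end{lemma}

\begin{proof}
Both claims follow from $(1+10\eta)(1-\eta)^2\ge1+\eta$.
\end{proof}

Our last lemma says that only the behavior of $\Lambda$ at infinity matters.

\begin{lemma}\label{lem:stable}
Suppose that $\Lambda$ and $\widetilde\Lambda$ both satisfy the assumptions of this section, and that $\widetilde\Lambda(u)-\Lambda(u)=O(u^{-\kappa})$ as $u\to\infty$. Let $\eta=E^{\min(1,\kappa)/5}$. Then for small $E$,
\[
\widetilde S((1+C\eta)E)\le S(E)\le\widetilde S((1-C\eta)E).
\]
\end{lemma}

\begin{proof}
By symmetry it is enough to prove the first inequality. Let $T=E^{-1/4}$. Then $TE\le\eta^3$, and $\widetilde\Lambda(u)\le(1+\eta)\Lambda(u)$ for $u\ge T$. Take a continuum $f$ with $I_E(f)<\infty$, normalized so that $\|f\wedge1\|=\eta\|f\|$. Let $g=(f-1)_+$ and $E'=(1+10\eta)E$.

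Since $g$ vanishes unless $f>1$, we have $\widetilde K_g(t)\le(1+\eta)K_f(t)$ for $t\ge T$. For these $t$, Lemma \ref{lem:compare} gives $\widetilde K_g(t)-t\,m_{E'}(g)\le(1+\eta)I_E(f)$. For $t<T$ the same expression is at most
\[
\widetilde K_g(T)\le(1+\eta)\left(I_E(f)+TE\|f\|^2\right),
\]
and $TE\|f\|^2\le\eta\|f\wedge1\|^2\ll\eta I_E(f)$ by Lemma \ref{lem:trunc}. Hence $\widetilde S(E')\le(1+C\eta)S(E)$, and \eqref{eq:scale} finishes the proof.
\end{proof}

\section{Between the Lattice and the Continuum}\label{sec:lattice}

In this section we show that passing between $\Z^d$ and $\R^d$ costs a factor $1+O(\sqrt E)$ in the energy. Call a lattice test function $\psi$ an \emph{$E$-subsolution} if $-\Delta\psi\le E\psi$ on all of $\Z^d$.

\begin{theorem}\label{thm:lattice}
There is a constant $C$ such that the following hold with $E'=(1+C\sqrt E)E$.
\begin{enumerate}
\item Every lattice test function $\phi$ has $I_E(\phi)\ge S(E')$.
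\item There is an $E'$-subsolution $\psi$, supported in a cube of volume $O(S(E))$, with $I_{E'}(\psi)\le(1+C\sqrt E)S(E)$.
\end{enumerate}
\end{theorem}

The proof uses two lemmas.

\begin{lemma}\label{lem:sub}
If $\phi$ is a lattice test function with $I_E(\phi)<\infty$, then there is an $E$-subsolution $\psi$, supported in the support of $\phi$, with $I_E(\psi)\le I_E(\phi)$.
\end{lemma}

\begin{proof}
Let $v$ be the potential given by Lemma \ref{lem:dual}. Let $\psi$ be a nonnegative ground state of $-\Delta+v$ on the support of $\phi$, extended by zero. Its eigenvalue is at most $E$ and $v\ge0$, so $\psi$ is an $E$-subsolution. Also $\sum v\psi^2\le m_E(\psi)$, so $I_E(\psi)\le\sum J(v)=I_E(\phi)$.
\end{proof}

\begin{lemma}\label{lem:interp}
Let $\psi$ be an $E$-subsolution and let $\Psi$ be its multilinear interpolation to $\R^d$. Then $\|\nabla\Psi\|\le\|\nabla\psi\|$ and $\|\Psi\|\ge(1-\sqrt{dE})\|\psi\|$. For every $h>0$,
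\[
\|\Psi\wedge h\|\le\|\psi\wedge h\|+dE\|\psi\| .
\]
\end{lemma}

\begin{proof}
For $\theta\in[0,1]^d$, the lattice function $\Psi(\cdot+\theta)$ is obtained from $\psi$ by $d$ steps of the form
\[
\psi\mapsto\psi',\qquad\psi'(x)=(1-\theta_i)\psi(x)+\theta_i\psi(x+e_i).
\]
Hence $\|\Psi(\cdot+\theta)-\psi\|\le\sqrt d\,\|\nabla\psi\|\le\sqrt{dE}\,\|\psi\|$, which gives the bound on $\|\Psi\|$. The bound on $\|\nabla\Psi\|$ is Jensen's inequality.

Say that an edge $xy$ crosses $h$ if $\psi(x)>h\ge\psi(y)$. Summing over such edges,
\[
\sum(\psi(x)-\psi(y))=\sum_{\psi(x)>h}-\Delta\psi(x)\le E\sum_{\psi(x)>h}\psi(x)\le\frac Eh\|\psi\|\,\|\psi\wedge h\| .
\]
The function $s\mapsto(s\wedge h)^2$ is convex on $[0,h]$, constant on $[h,\infty)$, and $2h$-Lipschitz. So $(\psi'(x)\wedge h)^2$ exceeds the corresponding average of $(\psi\wedge h)^2$ only on a crossing edge, and then by at most $2h|\psi(x)-\psi(x+e_i)|$. Therefore
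\[
\|\psi'\wedge h\|^2\le\|\psi\wedge h\|^2+2E\|\psi\|\,\|\psi\wedge h\|\le\left(\|\psi\wedge h\|+E\|\psi\|\right)^2 .
\]
Now $\psi'$ is again an $E$-subsolution, and $\|\psi'\|\le\|\psi\|$. We iterate $d$ times and integrate over $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lattice}]
(1) We may assume $I_E(\phi)<\infty$ and replace $\phi$ by the subsolution $\psi$ of Lemma \ref{lem:sub}. Choose $a$ with $\|\psi\wedge a\|=\sqrt E\|\psi\|$, and let $f=(\Psi-a)_+$. For $h\ge a$, Lemma \ref{lem:interp} gives $\|\Psi\wedge h\|\le(1+d\sqrt E)\|\psi\wedge h\|$. In particular
\[
\|f\|\ge\|\Psi\|-\|\Psi\wedge a\|\ge(1-C\sqrt E)\|\psi\| .
\]
For $h<a$ we have $f\wedge h\le\frac ha(\Psi\wedge a)$ and $\frac ha(\psi\wedge a)\le\psi\wedge h$. Thus
\[
\|f\wedge h\|\le(1+d\sqrt E)\|\psi\wedge h\|\quad\text{for all }h>0 .
\]
Since $\Lambda'$ decreases to $0$, we have $\Lambda(u)=\int_0^\infty(u\wedge y)\,\nu(dy)$ for the positive measure $\nu=-d\Lambda'$. It follows that $K_f\le(1+d\sqrt E)^2K_\psi$. Lemma \ref{lem:compare} and \eqref{eq:scale} give the claim.

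(2) Choose a continuum $f$ with $I_E(f)\le(1+\sqrt E)S(E)$. By the P\'olya--Szeg\H{o} inequality we may take $f$ to be a nonincreasing function of $r=|x|$. Let $f_1=(f-a)_+$, with $a$ as in Lemma \ref{lem:trunc} for $\eta=(2E/\Lambda(1))^{1/2}$. Then $f_1$ is supported in a ball of volume $O(S(E))$. Put
\[
f_2(r):=f_1(r+\sqrt d),\qquad\phi(x):=\int_{x+[0,1]^d}f_2\quad(x\in\Z^d).
\]
For $s\ge0$ we have $\int_0^\infty f_1'(r+s)^2r^{d-1}dr\le\int_0^\infty f_1'(r)^2r^{d-1}dr$. Hence $\|\nabla f_2\|\le\|\nabla f\|$ and $\|f_1-f_2\|\le\sqrt d\,\|\nabla f\|$. Jensen's inequality gives $\|\nabla\phi\|\le\|\nabla f_2\|$, and the Poincar\'e inequality on unit cubes gives $\|\phi\|\ge\|f_2\|-\|\nabla f_2\|$. As $\|\nabla f\|\le\sqrt E\|f\|$, we obtain $\|\phi\|\ge(1-C\sqrt E)\|f\|$.

By monotonicity, $\phi(x)\le f(y)$ for all $y\in x+[0,1]^d$. So $K_\phi\le K_f$, and we conclude with Lemmas \ref{lem:compare} and \ref{lem:sub}.
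\end{proof}

\section{A Small Family of Test Functions}\label{sec:upper}

In this section we bound the probability of a small eigenvalue from above. We write $\cL=\log(1/E)$, so that $\delta=\sqrt E\cL$, and we fix a cube $B$ of side at most $3/E$.

\begin{theorem}\label{thm:upper}
With $S_*:=S((1+27\delta)E)$ we have
\[
\Prob(\lambda(B)\le E)\le\exp\left(-(1-C\delta)S_*\right).
\]
\end{theorem}

We first construct the family. Let $\mathcal K_M$ be the set of $u\ge0$ supported in $B$ with $\|\Delta u\|_1\le M$, the norm being taken over all of $\Z^d$.

\begin{lemma}\label{lem:net}
For $1\le M\le|B|$ there is a set $\mathcal N\subset\mathcal K_M$ with $\log|\mathcal N|\ll M\cL^2$ and the following property. For every $u\in\mathcal K_M$, some $\tilde u\in\mathcal N$ satisfies $\|u-\tilde u\|_\infty\le1$ and $\|\Delta\tilde u\|_1\le\|\Delta u\|_1$.
\end{lemma}

\begin{proof}
Give the functions supported in $B$ the inner product $\ip{\nabla f}{\nabla g}$. Let $G_x$ be the Dirichlet Green function of $B$ with pole $x$, so that $\ip{\nabla f}{\nabla G_x}=f(x)$. Since $d\ge2$, we have $\|\nabla G_x\|^2=G_x(x)\le\gamma$ with $\gamma=C\cL$; see \cite[Chapter 4]{LL}. For $u\in\mathcal K_M$ this gives
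\[
\|u\|_\infty^2\le\gamma\|\nabla u\|^2\le\gamma M\|u\|_\infty,
\]
so $\|u\|_\infty\le\gamma M$.

For $D\subset B$, let $u_D$ be the orthogonal projection of $u$ onto the span of the $G_x$ with $x\in D$. It equals $u$ on $D$ and is harmonic on $B\setminus D$. The residual $z=u-u_D$ satisfies
\[
\|\nabla z\|^2=\ip{\nabla z}{\nabla u}\le M\|z\|_\infty .
\]
Start with $D=\emptyset$, and repeatedly add a site at which $|z|$ is largest. Each step lowers $\|\nabla z\|^2$ by at least $\|z\|_\infty^2/\gamma$. So its value $\mathcal E_k$ after $k$ steps obeys
\[
\mathcal E_{k+1}\le\mathcal E_k-\frac{\mathcal E_k^2}{\gamma M^2},\qquad\text{whence}\qquad\mathcal E_k\le\frac{\gamma M^2}k .
\]
After $\lceil\gamma M\rceil$ steps we have $\mathcal E_k\le M$. Each later step with $\|z\|_\infty>1/4$ lowers $\mathcal E_k$ by at least $1/(16\gamma)$. We therefore reach a set with $|D|\le17\gamma M+1$ and $\|u-u_D\|_\infty\le1/4$.

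Round the values of $u$ on $D$ to multiples of $1/2$. By the maximum principle this changes the harmonic extension by at most $1/4$. Thus $\mathcal K_M$ is covered by at most
\[
\left(1+|B|(2\gamma M+2)\right)^{17\gamma M+1}=\exp\left(O(M\cL^2)\right)
\]
closed $\ell^\infty$ balls of radius $1/2$. In each ball that meets $\mathcal K_M$, choose an element of $\mathcal K_M$ with $\|\Delta\tilde u\|_1$ least. These elements form $\mathcal N$.
\end{proof}

The next lemma keeps the ground state from spreading over too large a volume.

\begin{lemma}\label{lem:spread}
There is $c_0>0$ such that, for every $w>0$, the following event has probability at most $e^{-c_0w}$: some $g$ supported in $B$ satisfies
\[
0\le g\le1,\qquad\|g\|^2\ge w,\qquad\ip g{Hg}\le\cL^{-2}\|g\|^2 .
\]
\end{lemma}

\begin{proof}
Fix $v_1>0$ with $\alpha:=\mu([v_1,\infty))>0$. Tile $\Z^d$ by cubes of side $n=\lceil\cL^{2/3}\rceil$. Call a tile good if $V\ge v_1$ on at least $\alpha n^d/2$ of its sites. By Chernoff's bound, a tile is bad with probability at most $e^{-\alpha n^d/8}$. On a good tile $T$, the Poincar\'e inequality gives
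\[
\sum_Tg^2\ll n^2\Big(\sum_{\text{edges }xy\subset T}(g(x)-g(y))^2+\sum_TVg^2\Big).
\]
So for $g$ as in the statement, the good tiles carry at most half of $\|g\|^2$. At least $k=\lceil w/(2n^d)\rceil$ bad tiles must then meet $B$. Since $n^d\ge\cL^{4/3}$ and $\log|B|\ll\cL$, the probability of this is at most $(|B|e^{-\alpha n^d/8})^k\le e^{-\alpha w/32}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
For finitely supported $f$ we have Kato's inequality $-\Delta(f-1)_+\le\mathbf 1_{f>1}(-\Delta f)$. The Laplacian of a finitely supported function sums to zero, so
\begin{equation}\label{eq:kato}
\|\Delta(f-1)_+\|_1\le2\sum_{f>1}(-\Delta f)_+\le\|\Delta f\|_1 .
\end{equation}

Suppose $\lambda:=\lambda(B)\le E$. Let $\psi\ge0$ be the ground state of $H_B$, scaled so that $g:=\psi\wedge1$ has $\|g\|=\delta\|\psi\|$. Then
\[
\ip g{Hg}\le\ip\psi{H\psi}\le E\|\psi\|^2=\cL^{-2}\|g\|^2 .
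\]
By Lemma \ref{lem:spread}, outside an event of probability $e^{-S_*}$ we have $\|g\|^2\le w:=\min(S_*/c_0,|B|)$. Assume this, and put $u=(\psi-1)_+$. As $\psi$ is an $E$-subsolution, \eqref{eq:kato} gives
\begin{equation}\label{eq:mass}
\|\Delta u\|_1\le2E\ip g\psi\le2\delta E\|\psi\|^2=2\delta\cL^{-2}\|g\|^2 .
\end{equation}
Hence $u\in\mathcal K_M$ for the deterministic value $M=\max(1,2\delta\cL^{-2}w)$. Since $S_*\gg1/E$, the corresponding set $\mathcal N$ has $\log|\mathcal N|\ll\delta S_*$.

Take $\tilde u$ as in Lemma \ref{lem:net}, and set
\[
\phi:=(\tilde u-1)_+,\qquad z:=\psi-\phi=g+(u-\phi).
\]
Then $(\psi-3)_+\le\phi\le u$, so $0\le z\le3g$ and $0\le u-\phi\le2$. By \eqref{eq:kato} and \eqref{eq:mass},
\[
\|\nabla(u-\phi)\|^2\le2\left(\|\Delta u\|_1+\|\Delta\phi\|_1\right)\le8\delta E\|\psi\|^2 .
\]
Because $g$ is a nondecreasing $1$-Lipschitz function of $\psi$ and $0\le g\le\psi$,
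\[
\ip g{Hg}\le\ip g{H\psi}=\lambda\ip g\psi\le\delta E\|\psi\|^2 .
\]
Since $(H_B-\lambda)\psi=0$, these two bounds yield
\begin{align*}
\ip\phi{(H-\lambda)\phi}&=\ip z{(H-\lambda)z}\\
&\le9\ip g{Hg}+2\|\nabla(u-\phi)\|^2\le25\,\delta E\|\psi\|^2 .
\end{align*}
Also $\|\phi\|\ge(1-3\delta)\|\psi\|$. Therefore $\phi\ne0$ and
\[
\ip\phi{H\phi}\le(1+26\delta)E\|\phi\|^2 .
\]
There are at most $|\mathcal N|$ possibilities for $\phi$. For each of them the last inequality has probability at most $e^{-S_*}$, by \eqref{eq:chernoff} and Theorem \ref{thm:lattice}(1). Thus $\Prob(\lambda(B)\le E)\le(1+|\mathcal N|)e^{-S_*}$.
\end{proof}

\section{The Cost of a Single Well}\label{sec:lower}

In this section we prove the matching lower bound by Cram\'er's change of measure. Some care is needed because $\mu$ is arbitrary.

\begin{theorem}\label{thm:lower}
There is a cube $B$ with $|B|\ll S(E)$ such that
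\[
\Prob\left(\lambda(B)\le(1+C\delta)E\right)\ge\exp\left(-(1+C\delta)S(E)\right).
\]
\end{theorem}

For $u\ge0$, let $\mu_u(dv)=e^{\Lambda(u)-uv}\mu(dv)$.

\begin{lemma}\label{lem:moment}
We have $\int(uv)^2\mu_u(dv)\le5\Lambda(u)(1+\Lambda(u))$.
\end{lemma}

\begin{proof}
Write $\Lambda=\Lambda(u)$. If $\Lambda\le1$, the inequality $y^2e^{-y}\le2(1-e^{-y})$ bounds the integral by $2(e^\Lambda-1)\le4\Lambda$. If $\Lambda\ge1$, the inequality $\mu_u(\{v:uv>y\})\le e^{\Lambda-y}$ bounds it by $\Lambda^2+2\Lambda+2\le5\Lambda^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Take $E'$, $\psi$ and the cube $B$ from Theorem \ref{thm:lattice}(2), with $\|\psi\|=1$. Since $\psi$ is an $E'$-subsolution, $\psi\le e^{sE'}e^{s\Delta}\psi$ for $s\ge0$. Taking $s=1/E'$ and using $e^{2s\Delta}(0,0)\ll s^{-d/2}$, we get
\begin{equation}\label{eq:sup}
\|\psi\|_\infty^2\ll E^{d/2}\le E .
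\end{equation}

Write $K=K_\psi$, $m=m_{E'}(\psi)$ and $m_1=m+2\delta E$, so that $0\le m<m_1\le2E$. The derivative $K'$ decreases from a value at least $\Lambda(1)$ to $0$. Choose $t$ with $K'(t)=m_1$. Let $\mathbf Q$ be the law under which the $V(x)$ are independent with laws $\mu_{t\psi(x)^2}$, and let
\[
Z=\sum_xZ_x,\qquad Z_x=t\psi(x)^2V(x).
\]
Then $d\Prob/d\mathbf Q=e^{Z-K(t)}$ and $\Ex_{\mathbf Q}Z=tm_1$.

Let $u_*=t\|\psi\|_\infty^2$. We have $\Lambda'(u_*)\le K'(t)\le2E<\Lambda'(1)$, so $u_*\ge1$. By \eqref{eq:concave} and \eqref{eq:sup},
\[
1+\Lambda(u_*)\ll\Lambda(u_*)\le\|\psi\|_\infty^2K(t)\ll EK(t).
\]
Lemma \ref{lem:moment} now gives $\Sigma:=\sum_x\Ex_{\mathbf Q}Z_x^2\ll EK(t)^2$.

The $Z_x$ are independent and nonnegative, and $e^{-y}\le1-y+y^2/2$ for $y\ge0$. So $\Ex_{\mathbf Q}e^{-s(Z-tm_1)}\le e^{s^2\Sigma/2}$ for $s\ge0$, and
\[
\mathbf Q\left(Z<tm_1-\delta K(t)\right)\le\exp\left(-\frac{\delta^2K(t)^2}{2\Sigma}\right)\le\exp\left(-c\log^2(1/E)\right).
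\]
By Markov's inequality, $\mathbf Q(Z\le(1+\delta)tm_1)\ge\delta/(1+\delta)$. Hence the event
\[
\mathcal G=\left\{tm_1-\delta K(t)\le Z\le(1+\delta)tm_1\right\}
\]
has $\mathbf Q(\mathcal G)\ge\delta/2$. Since $K(t)\le I_{E'}(\psi)+tm$ and $m_1\ge(1+\delta)m$,
\[
\Prob(\mathcal G)\ge\frac\delta2\,e^{tm_1-(1+\delta)K(t)}\ge\frac\delta2\,e^{-(1+\delta)I_{E'}(\psi)}\ge e^{-(1+C\delta)S(E)} .
\]
The last step uses $S(E)\gg1/E$. On $\mathcal G$ we have
\[
\ip\psi{H\psi}\le\|\nabla\psi\|^2+(1+\delta)m_1\le(1+C\delta)E.\qedhere
\]
\end{proof}

\section{The Optimal Well for a Power Law}\label{sec:well}

In this section we solve the variational problem to which all laws \eqref{eq:power} reduce. Let $\ell(y)=y$ for $y\le1$ and $\ell(y)=1+\log y$ for $y\ge1$. Let $L$ be large and $\Omega=e^L$. The function $\Lambda(u)=\ell(\Omega u)$ satisfies the assumptions of Section \ref{sec:var}. It has $\Lambda(1)>1$ and $J(v)=(\log(\Omega/v))_+$. Let $F(L)$ be the corresponding value of $S(1)$. All constants in this section depend only on $d$ and on the order of expansion.

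\begin{theorem}\label{thm:F}
Let $X>1$ solve $X-\log X=L$. There are constants $a_k$, with $a_0$ given by \eqref{eq:a0}, such that for every $n\ge1$,
\[
F(L)=\omega j^d\left(X+\sum_{k=0}^{n-1}a_kX^{-k}+O(X^{-n})\right)\quad\text{as }L\to\infty .
\]
\end{theorem}

We begin by reducing the problem to an ordinary differential equation.

\begin{lemma}\label{lem:min}
There are $0<\eps\le1/L$ and a radial nonincreasing $C^2$ test function $f$, with $f(0)=1$, such that $v=\min(\Omega,\eps/f^2)$ attains $F(L)$ and $\Delta f=(v-1)f$. With $U(s):=\eps\,\ell(\Omega s^2/\eps)-s^2$ we have
\begin{equation}\label{eq:energy}
0\le f'(r)^2-U(f(r))\le2(d-1)f(r)/r .
\end{equation}
\end{lemma}

\begin{proof}
We have $I_1(f)=\sup_t\mathcal A_t(f)$, where
\[
\mathcal A_t(f)=t\|\nabla f\|^2+\int\left(\ell(\Omega tf^2)-tf^2\right).
\]
Take a minimizing sequence of radial nonincreasing $f_n$ with $\|f_n\|=1$. Then $\|\nabla f_n\|\le1$. Along a subsequence, $f_n\to f$ weakly in $H^1$, strongly in $L^2_{\rm loc}$, and almost everywhere.

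Fix $t$. Since $f_n(r)^2\le1/(\omega r^d)$, the integrand equals $(\Omega-1)tf_n^2\ge0$ outside a ball independent of $n$. Strong convergence inside this ball and Fatou's lemma outside give $\mathcal A_t(f)\le\liminf\mathcal A_t(f_n)\le F(L)$. If $f$ were zero, we would have $\liminf\mathcal A_t(f_n)\ge(\Omega-1)t$, which is impossible for large $t$. So $f$ is a minimizer.

As $\ell$ is unbounded, $m_1(f)>0$. By Lemma \ref{lem:dual}, a potential $v=\min(\Omega,\eps/f^2)$ attains $F(L)$; giving it the value $\Omega$ where $f=0$ changes nothing. If the spectrum of $-\Delta+v$ reached below $1$, then a slightly larger multiple of $v$ would be admissible and cheaper. So $f$ is a ground state with eigenvalue $1$. Since $v$ is bounded and $vf$ is a Lipschitz function of $f$, elliptic regularity shows that $f$ is $C^2$. Rescale $f$ and $\eps$ so that $f(0)=1$. Then $v(0)=\min v\le1$, so $\eps=v(0)\le1$.

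The radial equation is $f''+(d-1)f'/r=U'(f)/2$. Hence $\mathcal E(r):=f'^2-U(f)$ satisfies $\mathcal E'=-2(d-1)f'^2/r$. It tends to $0$ at infinity, because $f\to0$ and $\liminf|f'|=0$. Therefore
\[
0\le\mathcal E(r)\le-U(1)=1-\eps(1+L-\log\eps).
\]
This gives $\eps\le1/L$, and also $f'^2\le U(f)-U(1)\le1$. Integrating $\mathcal E'$ from $r$ to $\infty$ now gives \eqref{eq:energy}.
\end{proof}

Let $s_0=(\eps/\Omega)^{1/2}$, and let $R$ be the radius of the ball $\{f>s_0\}$. In this ball
\begin{equation}\label{eq:ode}
f''+\frac{d-1}rf'+f=\frac\eps f,\qquad f(0)=1,\quad f'(0)=0,
\end{equation}
and outside it $J(v)=0$. So
\begin{equation}\label{eq:Fformula}
F(L)=\omega R^d(L-\log\eps)+\int_{|x|<R}\log f^2 .
\end{equation}
We say that a quantity \emph{has an expansion} if, as $L\to\infty$, it has an asymptotic power series in $\eps$ whose coefficients depend only on $d$. Put $q:=b'(j)^2$ and $\sigma:=\exp(-\eps^{-1/2})$. Note that $\sigma$ is smaller than every power of $\eps$.

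\begin{lemma}\label{lem:expand}
The three quantities
\[
\eps(L-\log\eps),\qquad R,\qquad\int_{|x|<R}\log f^2
\]
have expansions, with constant terms $q$, $j$ and $\int_{|x|<j}\log b^2$. Moreover $s_0<\sigma$, and
\begin{equation}\label{eq:slope}
|f'|\gg1\ \text{ where }\sigma\le f\le\tfrac12,\qquad|f'|\gg\eps^{1/2}\ \text{ where }s_0\le f\le\sigma .
\end{equation}
\end{lemma}

\begin{proof}
Problem \eqref{eq:ode} is equivalent to the Volterra equation
\[
f(r)=1+\int_0^r\rho^{1-d}\int_0^\rho\tau^{d-1}\left(\frac\eps{f(\tau)}-f(\tau)\right)d\tau\,d\rho .
\]
On compact subintervals of $[0,j)$ its solution depends smoothly on small $\eps$, and equals $b$ at $\eps=0$. Recall that $b'<0$ on $(0,j]$. So the radius at which $f=1/2$, the slope there, and $\int_{f>1/2}\log f^2$ are smooth functions of $\eps$.

Below height $1/2$ we use $s=f$ as the independent variable, and set $Q=f'^2-2\eps\log s$. Then \eqref{eq:ode} becomes
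\begin{equation}\label{eq:system}
\begin{aligned}
\frac{dr}{ds}&=-(Q+2\eps\log s)^{-1/2},\\
\frac{dQ}{ds}&=-2s+\frac{2(d-1)}r(Q+2\eps\log s)^{1/2}.
\end{aligned}
\end{equation}
Write this as $Y'=\Phi(s,Y,\eps\log s)$ with $Y=(r,Q)$. For $\eps=0$ the solution $Y_0$ comes from $b$, and both of its components are bounded away from $0$ on $[0,1/2]$. So $\Phi$ is smooth near the compact curve $\{(s,Y_0(s),0):0\le s\le1/2\}$.

Substitute a formal series $\sum\eps^kY_k(s)$, with initial values at $s=1/2$ taken from the Taylor series of $Y(1/2)$. For $k\ge1$ we get a linear equation
\[
Y_k'=\partial_Y\Phi(s,Y_0,0)\,Y_k+P_k,
\]
where $P_k$ is a polynomial in $\log s$ and $Y_1,\dots,Y_{k-1}$ with bounded coefficients. Powers of $\log s$ are integrable. By induction, each $Y_k$ extends continuously to $s=0$, with $Y_k(s)=Y_k(0)+O(s^{1/2})$.

On $[\sigma,1/2]$ we have $|\eps\log s|\le\eps^{1/2}$. By Taylor's theorem, the sum of the first $n$ terms solves \eqref{eq:system} there up to an error $O(\eps^n|\log s|^n)$, whose integral is $O(\eps^n)$. Gronwall's inequality shows that the true solution of \eqref{eq:system} exists on this interval and satisfies
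\begin{equation}\label{eq:uniform}
Y(s)=\sum_{k<n}\eps^kY_k(s)+O(\eps^n)\qquad(\sigma\le s\le\tfrac12).
\end{equation}
In particular $Q+2\eps\log s\gg1$. This solution describes $f$ down to the height $s_1=\max(\sigma,s_0)$.

At that height, \eqref{eq:energy} reads
\begin{equation}\label{eq:match}
Q(s_1)=\eps(1+L-\log\eps)+O(s_1).
\end{equation}
Since $s_1\to0$, we have $Q(s_1)\to q$, and hence $\eps L\to q$. So $s_0\le e^{-L/2}<\sigma$ for large $L$, and $s_1=\sigma$. Now \eqref{eq:uniform} and \eqref{eq:match} give the expansion of $\eps(L-\log\eps)$.

For $s_0\le f\le\sigma$, \eqref{eq:energy} gives $f'^2\ge\eps-\sigma^2$, which completes \eqref{eq:slope}. Thus $R=r(\sigma)+O(\sigma\eps^{-1/2})$, and the expansion of $R$ follows from \eqref{eq:uniform}. Finally,
\[
\int_{s_0<f\le1/2}\log f^2=2d\omega\int_{s_0}^{1/2}\frac{r^{d-1}\log s}{(Q+2\eps\log s)^{1/2}}\,ds .
\]
By \eqref{eq:slope}, the range $s<\sigma$ contributes less than any power of $\eps$. On $[\sigma,1/2]$ we insert \eqref{eq:uniform} and expand in $\eps$. The coefficients are bounded by powers of $|\log s|$, and the remainder is $O(\eps^n|\log s|^{n+1})$. Integrating term by term, and extending the integrals to $0$, gives the last expansion.
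\end{proof}

To identify $a_0$ we need one more coefficient.

\begin{lemma}\label{lem:radius}
We have $R^d=j^d\left(1+\eps/q+o(\eps)\right)$.
\end{lemma}

\begin{proof}
Let $\tilde b(r)=b(jr/R)$, which vanishes at $r=R$. Green's identity and \eqref{eq:ode} give
\[
\left(1-\frac{j^2}{R^2}\right)\int_{|x|<R}f\tilde b=\eps\int_{|x|<R}\frac{\tilde b}f+O(s_0).
\]
Both $f$ and $\tilde b$ tend to $b$ on $[0,j)$. So the integral on the left tends to $\int_{|x|<j}b^2$, which equals $\frac d2\omega j^dq$ by Rellich's identity.

On the right, use $\tilde b(r)\ll R-r$ and \eqref{eq:slope}. These show that $\tilde b/f\ll1$ where $f\ge\sigma\eps^{-1/2}$. The remaining shell has width $O(\sigma\eps^{-1/2})$, and there $\tilde b/f\ll\eps^{-1/2}$. By bounded convergence the integral tends to $\omega j^d$. Therefore $1-j^2/R^2\sim2\eps/(dq)$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:F}]
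Put $y=\eps X$. Then $y\to q$ and $L-\log\eps=X-\log y$. By Lemma \ref{lem:expand} there are constants $q_k$ with
\[
y-\frac{y\log y}X=q+\sum_{k=1}^{n-1}q_k\left(\frac yX\right)^k+O(X^{-n})
\]
for every $n$. By the implicit function theorem at $(y,1/X)=(q,0)$, the quantity $y$ has an asymptotic power series in $1/X$. The same then holds for $\eps$, for $R$, and for the integral in \eqref{eq:Fformula}. This gives an expansion of $F(L)$ of the stated form.

By Lemma \ref{lem:radius}, $R^d=j^d(1+1/X+o(1/X))$. So \eqref{eq:Fformula} yields
\[
F(L)=\omega j^d(X+1-\log q)+\int_{|x|<j}\log b^2+o(1),
\]
which is \eqref{eq:a0}.
\end{proof}

\section{Proof of Theorems \ref{thm:expansion} and \ref{thm:general}}\label{sec:proofs}

In this section we assemble the preceding estimates.

\begin{proof}[Proof of Theorem \ref{thm:general}]
Apply the upper bound of Lemma \ref{lem:bracket} with $n=\lceil1/E\rceil$, and then Theorem \ref{thm:upper} at the energy $E+Cn^{-2}$. Since $\delta S(2E)\to\infty$, the factor $2^d$ is harmless, and
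\[
-\log N(E)\ge(1-C\delta)\,S((1+C\delta)E).
\]

For the other direction, apply Theorem \ref{thm:lower} at $E_-=(1-C_1\delta)E$. If $C_1$ is large enough, its event implies $\lambda(B)\le E$. The lower bound of Lemma \ref{lem:bracket} then gives
\[
-\log N(E)\le(1+C\delta)S(E_-)+\log S(E_-)+C .
\]
As $S(E_-)\gg1/E$, the last two terms are $O(S(E_-)^{1/2})=O(\delta S(E_-))$. In both bounds, \eqref{eq:scale} moves the factor $1\pm C\delta$ into the argument of $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:expansion}]
By \eqref{eq:power},
\[
\Ex\,e^{-uV(0)}=u\int_0^\infty e^{-uv}\mu([0,v])\,dv=A\,\Gamma(\beta+1)u^{-\beta}\left(1+O(u^{-\kappa})\right).
\]
With $v_0$ as in \eqref{eq:v0}, this says that $\Lambda(u)=\widetilde\Lambda(u)+O(u^{-\kappa})$, where $\widetilde\Lambda(u)=\beta\,\ell(v_0u/\beta)$. The rate function of $\widetilde\Lambda$ is $\beta(\log(v_0/v))_+$. Rescaling lengths by $\sqrt E$ and potentials by $E$ in \eqref{eq:S} gives
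\[
\widetilde S(E)=\beta E^{-d/2}F\left(\log(v_0/E)\right).
\]
By Theorem \ref{thm:general} and Lemma \ref{lem:stable}, there is $c>0$ such that
\[
\widetilde S\left((1+E^c)E\right)\le-\log N(E)\le\widetilde S\left((1-E^c)E\right).
\]
Multiplying $E$ by $1\pm E^c$ changes $X$ by $O(E^c)$, which is smaller than every power of $1/X$. The result follows from Theorem \ref{thm:F}.
\end{proof}

\section{Proof of Theorem \ref{thm:box}}\label{sec:box}

In this section we pass from tail estimates to an almost sure statement by the usual Borel--Cantelli argument, as in \cite{BK,SM}.

\begin{proof}[Proof of Theorem \ref{thm:box}]
Write $\delta=\delta(E_n)$. By Lemma \ref{lem:scale} we have $E_n\to0$ and $E_n\gg1/\log n$. So $\delta\log n\ge\sqrt{\log n}$ for large $n$. By \eqref{eq:scale} and the definition of $E_n$,
\begin{equation}\label{eq:En}
\begin{aligned}
S(\theta E_n)&\le\theta^{-1}d\log n\quad\text{if }\theta>1,\\
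S(\theta E_n)&\ge\theta^{-1}d\log n\quad\text{if }\theta<1 .
\end{aligned}
\end{equation}
Let $C_1$ be a large constant. Lemma \ref{lem:bracket}, Theorem \ref{thm:general} and \eqref{eq:En} give
\[
\Prob\left(\lambda(B_{2n})\le(1-C_1\delta)E_n\right)\le(3n)^de^{-S((1-\delta)E_n)}\le3^dn^{-d\delta}.
\]
Next apply Theorem \ref{thm:lower} at the energy $(1+C_1\delta)E_n$. By \eqref{eq:En} it provides a cube $B$ of volume $O(\log n)$ and a constant $C_2$ with
\[
\Prob\left(\lambda(B)\le(1+C_2\delta)E_n\right)\ge n^{-d(1-\delta)} .
\]
The box $B_n$ contains at least $cn^d/\log n$ disjoint translates of $B$. By independence,
\[
\Prob\left(\lambda(B_n)>(1+C_2\delta)E_n\right)\le\exp\left(-cn^{d\delta}/\log n\right).
\]

Both upper bounds are summable along $n=2^k$. So almost surely, for all large $n=2^k$ and all $n\le n'\le2n$,
\[
(1-C_1\delta)E_n\le\lambda(B_{2n})\le\lambda(B_{n'})\le\lambda(B_n)\le(1+C_2\delta)E_n .
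\]
Finally, \eqref{eq:En} gives $S((1-\delta)E_n)>d\log(2n)$. Hence $(1-\delta)E_n\le E_{n'}\le E_n$, and we may replace $E_n$ by $E_{n'}$.
\end{proof}

\end{document}
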